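# The residual spectrum is negligible: Sarnak's conjecture and limit multiplicities for semisimple groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** For semisimple groups over number fields we bound the residual automorphic spectrum with a power saving, simultaneously in the eigenvalue and the level. We deduce Sarnak's conjecture on the Weyl law for all congruence subgroups and all $K_\infty$-types, and the limit multiplicity property for principal congruence subgroups. No hypothesis on $L$-functions or intertwining operators is made.

## 1. Results

Langlands' spectral theorem, reproved by Delorme [D2] on the basis of [BL], reduces the automorphic $L^2$-space to the discrete spectra of Levi subgroups. It does not say how large the pieces are. One expects almost the whole spectrum to be cuspidal, and we prove this.

Let $F$ be a number field with ring of integers $\mathcal O$. Let $\mathsf G\subset \mathrm{GL}_m$ be a connected semisimple $F$-group, none of whose $F$-simple factors is compact at infinity. Put $G=\mathrm{Res}_{F/\mathbb Q}\mathsf G$, with centre $Z_G$, and $X=G(\mathbb Q)\backslash G(\mathbb A)$. Let $K_\infty\subset G(\mathbb R)$ be maximal compact, and put $d=\dim G(\mathbb R)/K_\infty$. Let $K(\mathfrak n)$ be the principal congruence subgroup of level $\mathfrak n$ in $K_0=\mathsf G(\widehat{\mathcal O})$, and let $N$ be the norm of $\mathfrak n$.

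Let $\Delta=-\sum E_i^2$, where $(E_i)$ is an orthonormal basis of $\mathrm{Lie}\,G(\mathbb R)$ for the inner product given by the Killing form and the Cartan involution. Fix an irreducible representation $\tau$ of $K_\infty$. On $\tau$-isotypic vectors, $\Delta$ is minus the Casimir operator plus a constant. Let $\mathcal H$ be the $\tau$-isotypic, $K(\mathfrak n)$-fixed part of $L^2(X)$, and let $\Pi_R$ be the projection onto the part of $\mathcal H$ where $\Delta\le R^2$. As usual, $L^2_{\rm disc}=L^2_{\rm cusp}\oplus L^2_{\rm res}$.

In the following theorems, $\delta>0$ depends only on $\mathsf G$.

**Theorem A.** For all $\mathfrak n$ and all $R\ge1$,
$$\dim \Pi_RL^2_{\rm res}(X)\ll_\tau [K_0:K(\mathfrak n)]\,R^d\,(NR)^{-\delta}.$$

Let $\Gamma\subset G(\mathbb Q)$ be a congruence subgroup. Let $N_*(R)$ be $(\dim\tau)^{-1}$ times the dimension of the $\tau$-isotypic part of $L^2_*(\Gamma\backslash G(\mathbb R))$ on which $\Delta\le R^2$. Let $c_d$ be $(2\pi)^{-d}$ times the volume of the unit ball of $\mathbb R^d$.

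**Theorem B.** Suppose $\tau$ is trivial on $\Gamma\cap Z_G$. Then $N_{\rm res}(R)\ll R^{d-\delta}$, and both $N_{\rm cusp}(R)$ and $N_{\rm disc}(R)$ equal
$$c_d\dim\tau\cdot\mathrm{vol}(\Gamma\backslash G(\mathbb R)/K_\infty)\,R^d+O(R^{d-\delta}).$$

Let $S$ be a finite set of places containing the archimedean ones. For $\mathfrak n$ prime to $S$ and $*\in\{\mathrm{cusp},\mathrm{disc}\}$, define a measure on the unitary dual of $\mathsf G(F_S)$ by
$$\mu^*_{\mathfrak n}=\frac{\mathrm{vol}\,K^S(\mathfrak n)}{\mathrm{vol}\,X}\sum_\pi m_*(\pi)\dim(\pi^S)^{K^S(\mathfrak n)}\,\delta_{\pi_S}.$$

**Theorem C.** For every bi-$K_\infty$-finite $f_S\in C_c^\infty(\mathsf G(F_S))$,
$$\int \mathrm{tr}\,\pi(f_S)\,d\mu_{\mathfrak n}^*(\pi)=f_S(1)+O_{f_S}(N^{-\delta}).$$
Hence the limit multiplicity property holds. That is, as $N\to\infty$, $\mu^*_{\mathfrak n}$ tends to Plancherel measure on Jordan measurable subsets of the tempered dual, and to zero on bounded sets of non-tempered representations.

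### Previous results

Sarnak [Sa] conjectured that $N_{\rm cusp}$ satisfies Weyl's law and that $N_{\rm res}$ has lower order; see [M2, Conjecture 1.1] for this formulation. Theorem B proves the conjecture.

* The best general bound was Müller's $N_{\rm res}(R)\ll R^{4d}$ [M1]. Ji [Ji] obtained the Weyl upper bound in low rank.
* The cuspidal Weyl law for split adjoint groups is due to Lindenstrauss–Venkatesh [LV] for trivial $\tau$, and to Maiti [Ma] for all $\tau$. Finis–Lapid [FL2] obtained a power saving for spherical forms on simply connected Chevalley groups. They note that bounding the residual spectrum remains open.
* Müller [M2] proved the full conjecture under a hypothesis (L) on automorphic $L$-functions. It is known for inner forms of $\mathrm{GL}_n$, quasi-split classical groups and $G_2$.
* Limit multiplicities for cocompact towers are due to DeGeorge–Wallach [DW] and Delorme [D1]. For non-compact quotients, [FLM] and [FL1] prove the property under two hypotheses on intertwining operators, (BD) and (TWN). Glazer–Lapid–Mao–Shusterman [GLMS] recently proved (BD) for all groups. Their limit multiplicity theorem still assumes (TWN).

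Theorems A–C are unconditional and include, for example, $F_4$, $E_6$, $E_7$ and $E_8$. The conditional results are sharper in two respects. Under (L), [M2] gives $N_{\rm res}\ll R^{d-1}$, whereas we do not compute $\delta$. Also, [FL1] treats non-principal congruence subgroups, which Theorem C does not.

### Method

We show that the non-cuspidal spectrum has little mass in a truncation of $X$ (Proposition 7). This uses the relation between local parameters found in [LV] and the amplifier of [FL2]. A new local estimate (Proposition 6) makes the argument uniform in the level.

That alone does not count residual forms, because they may have almost all their mass arbitrarily far out in the cusps. The main new step is Proposition 5, which bounds their number by the truncated mass nevertheless. Square-integrability makes the constant terms "outgoing", as in Lax–Phillips theory, with Hecke operators in place of the wave group. We exploit this through a weighted inner product, using that traces and determinants do not depend on the inner product.

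## 2. Notation and standard facts

The letters $c,C$ denote positive constants, depending only on $\mathsf G$, which may change from line to line. Implied constants may also depend on $\tau$. Put
$$D=[K_0:K(\mathfrak n)]R^d,\qquad Z=2NR.$$
Let $P_c$ be the cuspidal projection and $P_{nc}=1-P_c$. We write $\mathbf R(f)$ for right convolution, with kernel $\sum_\gamma f(x^{-1}\gamma y)$. Let $\|g\|$ be the usual height on $G(\mathbb A)$, let $o$ be the base point of $G(\mathbb R)/K_\infty$, and let $\mathcal B$ be a fixed compact neighbourhood of $1$ in $G(\mathbb R)^0$. Haar measures are normalised by the Riemannian metric and by $\mathrm{vol}\,K_\infty=\mathrm{vol}\,K_0=1$.

If $G$ is anisotropic, everything is cuspidal and only Lemma 2 is needed, with $h=0$. So we assume that the $\mathbb Q$-rank $r$ is positive.

### 2.1 Reduction theory

See [MW, I.2]. Fix a minimal parabolic $P_0=M_0U_0$ with split torus $A_0$, the Iwasawa map $H:G(\mathbb A)\to\mathfrak a_0$, and a Siegel set $\mathfrak S$ covering $X$. Every $x\in\mathfrak S$ has the form $\exp(H(x))g_0$ with $g_0$ in a fixed compact set, and $\alpha(H(x))\ge-C$ for all simple roots $\alpha$. The measure on $\mathfrak S$ projects to $O(e^{-2\rho_0(H)}dH)$.

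For a standard parabolic $P=MU$, let $I_P$ be the set of simple roots occurring in $U$. Let $P_\alpha=M_\alpha U_\alpha$ be the one with $I_P=\{\alpha\}$. Let $\mu_\alpha$ be the primitive cocharacter on the ray of the fundamental coweight; we also view it as an $F$-cocharacter of $\mathsf G$. Let $H_1\in\mathfrak a_0$ be the point where all simple roots equal $1$, and rescale the fundamental weights so that $\varpi_\alpha(H_1)=1$.

The Bruhat decomposition gives
$$\varpi_\alpha(H(\gamma x))\le\varpi_\alpha(H(x))-c\,\alpha(H(x))+C\qquad(x\in\mathfrak S,\ \gamma\in G(\mathbb Q)\setminus P_\alpha(\mathbb Q)).\tag{1}$$
The function $\varpi_\alpha\circ H$ is left $P_\alpha(\mathbb Q)$-invariant. Define a function on $X$ by
$$h(x)=\max_\alpha\sup_{\gamma\in G(\mathbb Q)}\varpi_\alpha(H(\gamma x)).$$
On $\mathfrak S$ we have $h=\max_\alpha\varpi_\alpha(H)+O(1)$ and $1+|h|\asymp1+|H|$. Right translation by $y$ changes $H$ and $h$ by $O(1+\log\|y\|)$.

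If $u=\max_\beta\varpi_\beta(H)$, then
$$\varpi_\alpha(H)\ge u-s\quad\Longrightarrow\quad\alpha(H)\ge u-Cs.\tag{2}$$
Indeed, $uH_1-H=\sum c_\beta\beta^\vee$ with all $c_\beta\ge0$ and $c_\alpha\ll s$, and $\alpha(\beta^\vee)\le0$ for $\beta\neq\alpha$.

We use Langlands' criterion [MW, I.4.11]: if $\varphi$ is a square-integrable automorphic form, every normalised exponent $\lambda$ of its constant term $\varphi_P$ satisfies
$$\mathrm{Re}\langle\lambda,\mu_\alpha\rangle<0\qquad(\alpha\in I_P).\tag{3}$$
The criterion is stated there for cuspidal exponents, and every exponent is the restriction of a cuspidal one.

### 2.2 Hecke operators

Choose a maximal $\mathbb Q$-torus containing $A_0$. Let $L$ be its absolute cocharacter lattice and $W$ its absolute Weyl group. Put $(\lambda,\lambda')=\sum_\beta\beta(\lambda)\beta(\lambda')$, summed over the absolute roots. On $L_{\mathbb R}$, $\varpi_\alpha$ is a positive multiple of $(\cdot,\mu_\alpha)$. Put $\mathcal W=\bigcup_\alpha W\mu_\alpha$.

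Call a prime $q$ *admissible* if it is sufficiently large, does not divide $N$, and splits completely in the splitting field of the torus. For such $q$, the Satake isomorphism identifies the spherical Hecke algebra of $M(\mathbb Q_q)$ with $\mathbb C[L]^{W_M}$. A fixed element of $\mathbb C[L]^{W_M}$ corresponds to a function of size $q^{O(1)}$ supported in $\|m\|\le q^{O(1)}$.

This algebra acts on $K_q$-invariant functions on $U(\mathbb A)M(\mathbb Q)\backslash G(\mathbb A)$. If $x_q=umk$ is an Iwasawa decomposition, the action is
$$(s\varphi)(x)=\int_{M(\mathbb Q_q)}s(m')\,\delta_P(m')^{-1/2}\,\varphi(xk^{-1}m')\,dm'.\tag{4}$$
It extends the usual action of $\mathbb C[L]^W$. For $\alpha\in I_P$, the element $e^{\mu_\alpha}$ acts as normalised translation by $\mu_\alpha(q)\in M(\mathbb Q_q)$. Note that $H(\mu_\alpha(q))=-\mu_\alpha\log q$.

By Macdonald's formula, the spherical Plancherel measure $\mathrm{Pl}_q$ converges, as $q\to\infty$, to a measure of full support on the compact dual torus.

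### 2.3 Test functions

Let $\theta$ be an even function whose Fourier transform is smooth and supported in $[-s,s]$. Let $k_\theta\in C_c^\infty(G(\mathbb R))$ act in unitary representations as $\theta(\sqrt\Delta)$ on the $\tau$-isotypic part, and as zero on its complement. By finite propagation speed, $k_\theta$ is supported in $\mathrm{dist}(go,o)\le s$. The local Weyl law [Hö] gives $k_\theta(1)=\int\theta\,d\mathrm{Pl}_\tau$ for a positive measure satisfying
$$\mathrm{Pl}_\tau([0,R])=c_d(\dim\tau)^2R^d+O(R^{d-1}).\tag{5}$$

A *test function* is a bi-$K(\mathfrak n)$-invariant $f\in C_c^\infty(G(\mathbb A))$ with $e_\tau*f*e_\tau=f$, where $e_\tau$ is the idempotent of $\tau$. With $l=\dim G$, put
$$\|f\|_*=\sum_{i\le l}R^{-2i}\|\Delta^if\|_{L^2},\qquad \mathcal U=\{g:\mathrm{dist}(g_\infty o,o)\le1/R,\ g_f\in K(\mathfrak n)\}.$$

Fix a real $\theta_0$ as above, with $s=1/2$ and $\theta_0\ge1$ on $[0,1]$. Put $k_R=k_{\theta_0(\cdot/R)}$ and $f_R=k_R\otimes e_{K(\mathfrak n)}$, where $e_K=1_K/\mathrm{vol}\,K$. Then $f_R*f_R$ is supported in $\mathcal U$, and
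$$\Pi_R\le\mathbf R(f_R*f_R),\qquad |f_R*f_R|\ll D,\qquad\|f_R*f_R\|_*\ll D^{1/2}.\tag{6}$$

Write $\Lambda_\pi\in\mathrm{Hom}(L,\mathbb C)/W$ for infinitesimal characters. If $\pi$ is unitary and contains $\tau$, then $\mathrm{Re}\,\Lambda_\pi$ is bounded, and $\Delta$ acts on the $\tau$-isotypic part by $|\mathrm{Im}\,\Lambda_\pi|^2+O(1)$.

We use Arthur's multiplier theorem [A, III.4.2]. Let $k\in C_c^\infty(G(\mathbb R))$ be bi-$K_\infty$-finite and supported in the ball of radius $r_1$. Let $e$ be the Fourier–Laplace transform of a $W$-invariant distribution on $L_{\mathbb R}$ supported in the ball of radius $r_2$. Then there is a bi-$K_\infty$-finite $k^e\in C_c^\infty(G(\mathbb R))$, supported in the ball of radius $r_1+r_2$, with $\pi(k^e)=e(\Lambda_\pi)\pi(k)$ for all irreducible admissible $\pi$.

### 2.4 Finite places

For a finite place $v$, let $\mathfrak p\subset\mathcal O_v$ be the maximal ideal and $q_v$ its index. Let $K_v(n)\subset K_v=\mathsf G(\mathcal O_v)$ be the principal congruence subgroups, and put $\mathfrak g_v=\mathrm{Lie}\,\mathsf G(F_v)\cap M_m(\mathcal O_v)$.

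We use the orbit method [Ho], [JZ], [BS]. There is $j_v\ge1$ such that $\exp:\mathfrak p^{j_v}\mathfrak g_v\to K_v(j_v)$ is an isometric bijection and the following holds.

**(O1)** For every irreducible representation $\rho$ of $K_v$, the function $\mathrm{tr}\,\rho(\exp E)/\dim\rho$ on $\mathfrak p^{j_v}\mathfrak g_v$ is the average of a single $K_v$-orbit $\Omega(\rho)$ of additive characters.

In residue characteristic $2$, the character formula holds on the subgroup of squares of a uniform group. This is accommodated by increasing $j_v$.

All but finitely many places are *good*. At these, $\mathsf G$ and its standard parabolics have good reduction, the residue characteristic is large, $j_v=1$, and the following holds.

**(O2)** The irreducible characters of $K_v(1)$ are the functions $\exp E\mapsto|\Omega'|^{-1/2}\sum_{\omega\in\Omega'}\omega(E)$, where $\Omega'$ runs over the $K_v(1)$-orbits of additive characters.

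### 2.5 Sublevel estimates

See [KM, §3] and [KT].

**(S1)** Let $\Phi$ range over a fixed finite-dimensional space of real-analytic functions on $G(\mathbb R)^0$. Then $\mathrm{vol}\{y\in\mathcal B:|\Phi(y)|<\varepsilon\|\Phi\|\}\ll\varepsilon^c$.

**(S2)** For a fixed non-zero polynomial $\mathfrak d$ over $F$, the set of $\mathcal O_v$-points where $|\mathfrak d|_v\le\varepsilon$ has measure $\ll\varepsilon^c$, uniformly in $v$.

## 3. Geometric estimates

**Lemma 1.** For $x\in\mathfrak S$ and $H=H(x)$,
$$n(x):=\#\{\gamma\in G(\mathbb Q):x^{-1}\gamma x\in\mathcal U\}\ll e^{2\rho_0(H)}\big(e^{-c|H|}+Z^{-1}\big).$$
Consequently, for $0\le T'\le T$,
$$\|1_{h\le T}\Pi_R\|_{HS}^2\ll D(1+T)^r,\qquad\|1_{T'<h\le T}\Pi_R\|_{HS}^2\ll D\big(e^{-cT'}+(1+T)^rZ^{-1}\big).$$

*Proof.* Define $P=MU$ by $I_P=\{\alpha:\alpha(H)>C_0\}$, with $C_0$ a large constant. By (1), every $\gamma$ being counted lies in $P(\mathbb Q)$. The element $\exp(-H)\gamma\exp(H)$ is bounded, and conjugation by $\exp H$ is bounded on $M$. So the $M$-component of $\gamma$ lies in a fixed finite set.

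Two such elements with the same $M$-component differ by some $u\in U_0(\mathbb Q)$ with $x^{-1}ux\in\mathcal U^2$. The group $U_0(\mathbb R)$ acts freely and properly on the symmetric space, so $|\mathrm{Ad}(\exp(-H))\log u|\ll1/R$.

Take $F$-coordinates on the root spaces. Up to a fixed denominator, a coordinate of $\log u$ in the $\beta$-root space lies in $\mathfrak n$, and all its archimedean conjugates are $O(e^{\beta(H)}/R)$. The number of possibilities for it is
$$\ll1+N^{-1}(e^{\beta(H)}/R)^{[F:\mathbb Q]}\ll e^{[F:\mathbb Q]\beta(H)}\big(e^{-[F:\mathbb Q]\beta(H)}+Z^{-1}\big).$$
The last bracket is always $O(1)$. For the largest simple root it is $O(e^{-c|H|}+Z^{-1})$. Multiplying over all coordinates gives the first claim.

By (6), $\|1_{\mathcal E}\Pi_R\|_{HS}^2\ll D\int_{\mathcal E}n(x)\,dx$ for measurable $\mathcal E\subset X$. This gives the other claims. ∎

**Lemma 2.** Every test function satisfies $|f|\ll D^{1/2}\|f\|_*$. Fix a finite set $S$ of places, and suppose the exponents of $\mathfrak n$ at $S$ are bounded. Let $\Theta\ge2$. Suppose that on the support of $f$ we have $\|g\|\le\Theta$, and $g_v\in K_v$ for all $v\mid\mathfrak n$ outside $S$. Then
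$$\int_{h\le\log\Theta}\ \sum_{\gamma\in G(\mathbb Q)\setminus Z_G}|f(x^{-1}\gamma x)|\,dx\ll\Theta^CZ^{-c}D^{1/2}\|f\|_*.$$

*Proof.* The interior elliptic estimate on balls of radius $1/R$ in the symmetric space gives
$$|f(g)|^2\ll D\int_{g\mathcal U}\sum_{i\le l}|R^{-2i}\Delta^if|^2.\tag{7}$$
This proves the first claim.

Cover $\{h\le\log\Theta\}$ by $O(\Theta^C)$ sets $x_0\mathcal BK_0$, with $\|x_0\|\ll\Theta^C$ and $x_{0,f}$ bounded. Only $O(\Theta^C)$ elements $\gamma$ contribute, all of height $O(\Theta^C)$. Fix $x_0$ and a non-central $\gamma$, and put $g=x_0^{-1}\gamma x_0$. By Cauchy–Schwarz, (7) and Fubini, it suffices to prove that for $g'\in\mathrm{supp}f$,
$$\mathrm{vol}\{y\in\mathcal BK_0:y^{-1}gy\in g'\mathcal U\}\ll\Theta^CZ^{-c}.\tag{8}$$
This volume is a product of local factors.

*The archimedean factor.* Put $\Phi(y)=\|\mathrm{Ad}(y^{-1}g_\infty y)\|_{HS}^2-\|\mathrm{Ad}\,g'_\infty\|_{HS}^2$. On the set in question, $|\Phi|\ll\Theta^C/R$. Let $\mathfrak s$ be the Cartan complement of $\mathrm{Lie}\,K_\infty$. For $E\in\mathfrak s$,
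$$\frac{d^2}{ds^2}\Phi(\exp sE)\Big|_{s=0}=4\big\|\mathrm{ad}\big(E-\mathrm{Ad}(g_\infty)E\big)\,\mathrm{Ad}\,g_\infty\big\|_{HS}^2.$$
The ideal $\mathfrak s+[\mathfrak s,\mathfrak s]$ is defined over a number field. By our hypothesis on $\mathsf G$, its Galois conjugates span the Lie algebra. So $\mathrm{Ad}\,\gamma-1$ is non-zero on this ideal, and by the product formula its norm there is $\gg\Theta^{-C}$.

It follows that $\mathrm{Ad}\,g_\infty-1$ has norm $\gg\Theta^{-C}$ on the generating subspace $\mathfrak s$. Hence $\|\Phi\|\gg\Theta^{-C}$, and (S1) bounds the archimedean factor by $O(\Theta^CR^{-c})$.

*The finite factors.* Let $v\notin S$ occur in $\mathfrak n$ with exponent $n\ge1$. We may assume $g_v\in K_v$, since otherwise the set is empty. The local factor is at most the reciprocal of the size of the conjugacy class of $g_v$ in $K_v/K_v(n)$.

Let $e_v$ be maximal with $\mathrm{Ad}\,g_v\equiv1\bmod\mathfrak p^{e_v}$. The element $\exp E\in K_v(j_v)$ commutes with $g_v$ modulo $K_v(n)$ exactly when $(\mathrm{Ad}\,g_v-1)E\in\mathfrak p^n\mathfrak g_v$. So the class has at least $q_v^{n-j_v-e_v}$ elements. If $v$ is good and $e_v=0$, the centraliser of the reduction of $g_v$ is a proper algebraic subgroup of bounded degree, which gives a further factor $\gg q_v$.

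In all cases the class therefore has at least $c\,q_v^{n-2e_v}$ elements. The product formula, applied to a non-zero entry of $\mathrm{Ad}\,\gamma-1$, gives $\prod q_v^{e_v}\ll\Theta^C$. The finite factors thus contribute $O(\Theta^CN^{-1/2})$. This proves (8). ∎

For a smooth function $\varphi$, put $\varphi^\sharp(x)=\sup_{g\in\mathcal B}\max_i|E_i\varphi(xg)|$.

**Lemma 3.** Let $\varphi$ be a smooth $K(\mathfrak n)$-invariant function on $X$, let $x\in\mathfrak S$, and let $y\in G(\mathbb A_f)$. Suppose that $\alpha(H(x))\ge s\ge C\log(2N\|y\|)$ for all $\alpha\in I_P$. Then
$$|\varphi(xy)-\varphi_P(xy)|\ll(N\|y\|)^Ce^{-s}\varphi^\sharp(xy).$$

*Proof.* Use strong approximation for $U$. Modulo $U(\mathbb Q)$ on the left and $U(\mathbb A_f)\cap xyK(\mathfrak n)(xy)^{-1}$ on the right, every element of $U(\mathbb A)$ is represented by some $u\in U(\mathbb R)$ with $|\log u|\ll(N\|y\|)^C$. Then $uxy=xy\exp E$, where $E=\mathrm{Ad}(x_\infty^{-1})\log u$ has norm $\ll(N\|y\|)^Ce^{-s}$. Apply the mean value theorem. ∎

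**Lemma 4.** Let $\phi$ run over an orthonormal basis of $\Delta$-eigenfunctions in $\Pi_RL^2_{\rm cusp}$. For every $a\ge0$ there is $b$ such that
$$\sum_\phi\int_{h>b\log Z}e^{2ah}|\phi|^2\le Z^{-1}.$$
Consequently, for all $T\ge0$,
$$\|1_{h>T}P_c\Pi_R\|_{HS}^2\ll D\big(e^{-cT}+Z^{-1/2}\big).\tag{9}$$

*Proof.* By (6) and Lemma 1, $|\phi(x)|^2\ll Dn(x)\ll Z^Ce^{Ch(x)}$.

Apply Lemma 3 to $P_\alpha$, where $\alpha(H(x))$ is maximal. Together with elliptic regularity, it gives
$$|\phi(x)|\ll Z^Ce^{-ch(x)}\sup_{x\mathcal B^2}|\phi|.$$
This inequality is trivial when $h(x)\ll\log Z$, so it holds for all $x$. Iterating it gives $|\phi(x)|\ll_k Z^{C_k}e^{-kh(x)}$ for every $k$.

In particular, each $\phi$ has at least half its mass in a region $h\ll\log Z$. By Lemma 1 there are $O(D\log^rZ)$ functions $\phi$, and the first claim follows. Combining it with Lemma 1 gives (9). ∎

## 4. Counting residual forms inside a compact set

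**Proposition 5.** There is a constant $b$ such that
$$\dim\Pi_RL^2_{\rm res}\ll\log Z\cdot\Big(Z^{-1}+\big\|1_{h\le b\log Z}\,P_{nc}\,\Pi_{bR\log Z}\big\|^2_{HS}\Big).$$

*Proof.* We choose three large constants $a$, $q_0$, $b_0$, in that order. Let $q$ be the least admissible prime exceeding $q_0$. By Chebotarev's theorem, $\log q\ll_{q_0}\log Z$. Put $T=b_0\log Z$. Until the last line of the proof, implied constants may depend on $a$, but not on $q_0$ or $b_0$.

**Step 1: an operator on residual forms.** The space $\Pi_RL^2_{\rm res}$ has an orthonormal basis of automorphic forms that are eigenfunctions of $\Delta$ and of the Hecke algebra at $q$. For each of them, choose a representative $t\in\mathrm{Hom}(L,\mathbb C^\times)$ of its Satake parameter. Define $\lambda_t\in L_{\mathbb R}$ by $\log|t(\lambda)|=(\lambda_t,\lambda)$.

The root hyperplanes and the hyperplanes $\mu^\perp$, for $\mu\in\mathcal W$, cut $L_{\mathbb R}$ into finitely many relatively open rational cones. Fix one of these cones and a point $\nu\in L$ in it. Let $V$ be spanned by finitely many of the basis vectors whose $\lambda_t$ lies in this cone. It suffices to bound $\dim V$.

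Define $A\in\mathrm{GL}(V)$ by $A\varphi=t(\nu)\varphi$ on basis vectors. It commutes with $\Delta$. Every root has the same sign on $\lambda_t$ and on $\nu$, so $(\lambda_t,\nu)\ge0$. Therefore
$$|\det A|\ge1.\tag{10}$$
Expanding the identity $\prod_{\sigma\in W}\big(1-t(\nu)^{-1}t(\sigma\nu)\big)=0$ gives
$$\varphi=\sum_{k=1}^{|W|}s_k^G\,A^{-k}\varphi\qquad(\varphi\in V),\tag{11}$$
with $s_k^G\in\mathbb C[L]^W$ depending only on $\nu$.

**Step 2: constant terms are outgoing.** For a proper standard parabolic $P=MU$, put
$$W(P)=\{\sigma\in W:(\sigma\nu,\mu_\alpha)>0\text{ for all }\alpha\in I_P\}.$$
This set is stable under left multiplication by $W_M$.

Let $\varphi$ be a basis vector. Since $\mathbb C[L]^{W_M}$ is finite over $\mathbb C[L]^W$, the module $\mathbb C[L]^{W_M}\varphi_P$ has dimension at most a constant $n_0$. Each character occurring in it has the form $\sigma t$ with $\sigma\in W$.

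By (3), all eigenvalues of $e^{\mu_\alpha}$ on this module have modulus greater than $1$, for $\alpha\in I_P$. So if $\sigma t$ occurs, then $(\sigma\lambda_t,\mu_\alpha)>0$ for these $\alpha$. As $\nu$ and $\lambda_t$ lie in the same cone, $\sigma\in W(P)$.

Now $(\sigma t)(\sigma\nu)=t(\nu)$. Hence the element
$$\prod_{\sigma\in W(P)}\big(1-t(\nu)^{-1}e^{\sigma\nu}\big)^{n_0}\in\mathbb C[L]^{W_M}$$
annihilates $\varphi_P$. With $n=n_0|W|$, expansion and linearity give
$$\varphi_P=\sum_{k=1}^ns_k^P\,(A^{-k}\varphi)_P\qquad(\varphi\in V),\tag{12}$$
where $s_k^P\in\mathbb C[L]^{W_M}$ depends only on $P$ and $\nu$.

Every monomial $e^\lambda$ in $s_k^P$ has $\varpi_\alpha(\lambda)\ge c_0$ for all $\alpha\in I_P$, with $c_0>0$ a constant. The Satake isomorphism respects the grading by valuations of rational characters of $M$. So on the support of $s_k^P$,
$$\varpi_\alpha(H(m))\le-c_0\log q\qquad(\alpha\in I_P).\tag{13}$$

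**Step 3: a weighted estimate in the cusps.** Convolve $\exp(-a\max(h-T-C,0))$ with a fixed non-negative bi-$K_\infty K_0$-invariant bump function of integral $1$. This gives a smooth $K_\infty K_0$-invariant weight $w$ on $X$ such that
$$w=1\text{ on }\{h\le T\},\qquad w\asymp e^{-a\max(h-T,0)},\qquad|uw|\ll_u w$$
for every $u$ in the enveloping algebra.

Let $x\in\mathfrak S$ with $h(x)>2T$. Put $h_0=\max_\alpha\varpi_\alpha(H(x))$, so that $h_0\le h(x)\le h_0+O(1)$. Define $P$ by
$$I_P=\{\alpha:\varpi_\alpha(H(x))\ge h_0-C_1\log q\},$$
with $C_1$ a large constant. By (2), $\alpha(H(x))\ge T$ for $\alpha\in I_P$, once $b_0$ is large.

By (4), the right side of (12) at $x$ involves only points $xy$ with $y\in G(\mathbb Q_q)$ and $\|y\|\le q^C$. We claim that these points satisfy
$$h(xy)\le h(x)-c_0\log q.\tag{14}$$
We check that $\varpi_\alpha(H(\gamma xy))\le h_0-c_0\log q$ for all $\alpha$ and $\gamma$.

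* If $\alpha\notin I_P$, the left side is at most $h_0-C_1\log q+C\log q$. This suffices for large $C_1$.
* If $\alpha\in I_P$ and $\gamma\notin P_\alpha(\mathbb Q)$, then (1) bounds it by $h_0-cT+C\log q$. This suffices for large $b_0$.
* If $\alpha\in I_P$ and $\gamma\in P_\alpha(\mathbb Q)$, it equals $\varpi_\alpha(H(xy))$, and (13) applies.

By (14), $w(x)\ll q^{-ac_0}w(xy)$. Use Lemma 3 to replace each constant term in (12) by the function itself. Enlarge the range of $y$ to the whole ball $\|y\|\le q^C$, which is independent of $x$. Minkowski's inequality and the invariance of the measure on $X$ give
$$\|1_{h>2T}w\varphi\|\ll q^{C-ac_0}\sum_{k=1}^n\|wA^{-k}\varphi\|+(Nq)^Ce^{-T}\sum_{k=0}^n\|w(A^{-k}\varphi)^\sharp\|,$$
with $C$ independent of $a$.

Let $\|\cdot\|_{H^s}$ be the Sobolev norms on $X$ defined by the enveloping algebra. The local Sobolev inequality on $G(\mathbb R)$, integrated over $X$, gives $\|w\varphi^\sharp\|\ll\|w\varphi\|_{H^{2l}}$. Fix $a$ with $ac_0\ge C+1$. For large $b_0$ we obtain
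$$\|1_{h>2T}w\varphi\|\ll q^{-1}\sum_{k=0}^n\Big(\|wA^{-k}\varphi\|+R^{-2l}\|wA^{-k}\varphi\|_{H^{2l}}\Big)\qquad(\varphi\in V).\tag{15}$$

**Step 4: a determinant and a trace.** Give $V$ the inner product associated with
$$Q(\varphi)=\sum_{k=0}^n2^{-k}\|wA^{-k}\varphi\|^2,$$
and put $Q_0(\varphi)=\|w\varphi\|^2$. Choose a $Q$-orthonormal basis $(\varphi_i)$ that diagonalises $Q_0$. Put $v_i=w\varphi_i\in\mathcal H$ and $\beta_i=\|v_i\|^2$.

We have $(Q-Q_0)(\varphi)\le\frac12Q(A^{-1}\varphi)$. Taking determinants and using (10),
$$\prod_i(1-\beta_i)\le2^{-\dim V}.$$
On the other hand, (11) gives $Q_0\ll q^{C(1+a)}(Q-Q_0)$, so $1-\beta_i\ge q^{-O(1)}$. By convexity, $-\log(1-\beta_i)\ll\beta_i\log q$. Therefore
$$\sum_i\|v_i\|^2\gg\frac{\dim V}{\log q}.\tag{16}$$

The operator $w\Delta^{2l}w^{-1}-\Delta^{2l}$ has order less than $4l$. Its coefficients, in terms of invariant vector fields, are bounded together with all their derivatives. In any unitary representation one has the elliptic estimate $\|v\|_{H^{2l}}\asymp\|v\|+\|\Delta^lv\|$. Integration by parts and interpolation therefore give Gårding's inequality
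$$\|w\varphi\|_{H^{2l}}^2\ll\mathrm{Re}\langle w\Delta^{2l}\varphi,w\varphi\rangle+O(\|w\varphi\|^2)\qquad(\varphi\in V).$$
Apply it to $A^{-k}\varphi_i$, multiply by $2^{-k}$, and sum over $i$ and $k$. Since $A$ commutes with $\Delta$, the first terms on the right add up to $\mathrm{tr}(\Delta^{2l}|V)$, which is at most $R^{4l}\dim V$. Thus
$$\sum_i\sum_{k=0}^n\|wA^{-k}\varphi_i\|_{H^{2l}}^2\ll R^{4l}\dim V.\tag{17}$$

**Step 5: conclusion.** Put $\Pi'=\Pi_{R\log q}$. By (15) and (17),
$$\sum_i\|1_{h>2T}v_i\|^2\ll q^{-2}\dim V,\qquad\sum_i\|(1-\Pi')v_i\|^2\ll(\log q)^{-4l}\dim V.$$
For large $q_0$, both are negligible compared with (16). Hence
$$\frac{\dim V}{\log q}\ll\sum_i\|P_c\Pi'v_i\|^2+\sum_i\|1_{h\le2T}P_{nc}\Pi'v_i\|^2.\tag{18}$$

The $v_i$ are orthogonal and have norm at most $1$. So the second sum is at most $\|1_{h\le2T}P_{nc}\Pi'\|_{HS}^2$.

A cusp form $\phi$ is orthogonal to $\varphi_i$, so $\langle v_i,\phi\rangle=\langle v_i,(1-w^{-1})\phi\rangle$. By Bessel's inequality, the first sum in (18) is at most $\sum_\phi\|(1-w^{-1})\phi\|^2$, where $\phi$ runs over an orthonormal eigenbasis of $\Pi'L^2_{\rm cusp}$. The function $1-w^{-1}$ vanishes on $\{h\le T\}$ and is $O(e^{ah})$. By Lemma 4, this sum is $O(Z^{-1})$ for large $b_0$.

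Since $\log q\ll\log Z$, the proposition follows. ∎

Sections 3 and 4 do not use Eisenstein series. They already give $\dim\Pi_RL^2_{\rm disc}\ll D(\log Z)^C$, and hence a new proof of the trace class theorem of [M1] for congruence subgroups.

## 5. A representation of $K_v$ nearly determines the inducing central character

For an irreducible representation $\rho$ of $K_v$, let $\Xi(\rho)$ be the set of characters $\chi$ of $\mathcal O_v^\times$ such that $\rho$ occurs in
$$\mathrm{Ind}_{\mu_\alpha(\mathcal O_v^\times)U_\alpha(F_v)}^{\mathsf G(F_v)}\chi$$
for some $\alpha$. We give the irreducible representations of a finite group their Plancherel probabilities, proportional to $(\dim\rho)^2$.

**Proposition 6.** There is $\kappa>0$ such that $\mathbb E\,|\Xi(\rho)|^\kappa\le C$ on the dual of $K_v/K_v(n)$, for all $v$ and $n$.

*Proof.* Write $j=j_v$ and $J=K_v(j)$. By Mackey theory, it suffices to count those $\chi$ for which $\rho$ has a non-zero vector $\xi$ on which $\mu(\mathcal O_v^\times)U(F_v)\cap K_v$ acts by $\chi$. Here $(\mu,M,U)$ is one of boundedly many fixed conjugates of the triples $(\mu_\alpha,M_\alpha,U_\alpha)$. At good places no conjugation is needed. We fix one triple.

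*The case $n\le j$.* At the finitely many bad places, $\chi$ has bounded conductor. At good places, $\chi$ is trivial if $n=0$. If $n=1$, then $\chi$ is a restriction of the central character of a cuspidal support of $\rho$. By Harish-Chandra theory for finite reductive groups, this leaves at most $|W|$ possibilities.

Now let $n>j$. Let $B$ be the Killing form of $\mathsf G$, let $\mathfrak g_v^\vee$ be the dual lattice, and let $\psi$ be an additive character of conductor $\mathfrak p^n$. Through $\psi\circ B$, the orbit $\Omega(\rho)$ lies in $\mathfrak g_v^\vee/\mathfrak p^{n-j}\mathfrak g_v^\vee$. Choose $\rho$ at random, and then choose $Y\in\mathfrak g_v^\vee$ uniformly among the lifts of points of $\Omega(\rho)$. Comparing (O1) with the regular character shows that $Y$ is Haar distributed.

By Chevalley's restriction theorem there is a polynomial $\mathcal P(Y;z)$ over $F$, invariant in $Y$, which on a Cartan subalgebra equals $\prod_{\mu'}(z-B(Y,d\mu'))$. The product is over the distinct absolute Weyl conjugates of $\mu$. Let $\mathfrak d(Y)$ be the product of the discriminant of $\mathcal P(Y;\cdot)$ and the Weyl discriminant. It is a non-zero polynomial. Put $k(Y)=\max(0,\mathrm{val}\,\mathfrak d(Y))$.

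By (S2), the probability that $k(Y)\ge k$ is $O(q_v^{-ck})$. It therefore suffices to prove that the number of characters $\chi$ is
$$\ll q_v^{3k(Y)}.\tag{19}$$

*A general bound.* Integrate (O1) against $\chi^{-1}$ over $\mu(\mathcal O_v^\times)U(F_v)\cap J$. We find $Y'\in\Omega(\rho)$ such that
$$\psi\big(B(Y',x\,d\mu+E)\big)=\chi(e^x)\qquad\text{whenever }E\in\mathfrak u,\ \ x\,d\mu+E\in\mathfrak p^j\mathfrak g_v.$$
In particular, $Y'$ has a lift in $\mathfrak u^\perp=\mathfrak m+\mathfrak u$. For this lift, $z=B(Y',d\mu)$ is bounded and is a root of $\mathcal P(Y';\cdot)$. By invariance, $|\mathcal P(Y;z)|\ll q_v^{j-n}$.

If $z_1$ is the root of $\mathcal P(Y;\cdot)$ nearest to $z$, then
$$|\mathcal P(Y;z)|\ge|z-z_1|\prod_{i\ne1}|z_1-z_i|\gg|z-z_1|\,q_v^{-k(Y)}.$$
So $z$ takes $O(q_v^{k(Y)+j})$ values modulo $\mathfrak p^n$. Each value leaves $O(q_v^j)$ choices for $\chi$. The resulting bound $O(q_v^{k(Y)+2j})$ proves (19), unless $v$ is good and $k(Y)=0$.

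*The remaining case.* Now every element of $\Omega(\rho)$ is regular semisimple modulo $\mathfrak p$. Decompose $\rho=\bigoplus\rho[\Omega']$ into $J$-isotypic parts, indexed by the $J$-orbits in (O2). Take a non-zero component $\xi_{\Omega'}$ of $\xi$.

This component is fixed by $U\cap J$, so $\Omega'$ meets $\mathfrak m+\mathfrak u$. An integral element of $\mathfrak m+\mathfrak u$ with regular semisimple reduction is $U(\mathcal O_v)$-conjugate to its $\mathfrak m$-component. As $\xi$ is fixed by $U(\mathcal O_v)$, we may assume that $\Omega'$ contains some $Y'\in\mathfrak m$. Then $\mu(\mathcal O_v^\times)$ preserves $\rho[\Omega']$ and acts on $\xi_{\Omega'}$ by $\chi$.

We claim that $\Omega'$ determines $\chi$; compare the use of Iwahori factorisations in [CMO]. Let $\bar U$ be opposite to $U$. Since $Y'\perp\bar{\mathfrak u}$, (O2) gives a non-zero vector $\xi'\in\rho[\Omega']$ fixed by $\bar U\cap J$. We may take it to be an eigenvector of $\mu(\mathcal O_v^\times)$, with a character $\chi'$ chosen independently of $\chi$.

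By Clifford theory, $\rho[\Omega']$ is irreducible under the stabiliser $K'$ of $\Omega'$. The centraliser of $Y'$ modulo $\mathfrak p$ is a maximal torus containing $\mu$, so $K'\subset M(\mathcal O_v)J$. Thus every $s\in K'$ has the form $\bar umu$, with $\bar u\in\bar U\cap J$, $m\in M(\mathcal O_v)$ and $u\in U\cap J$. For some such $s$,
$$0\ne\langle s\xi_{\Omega'},\xi'\rangle=\langle m\xi_{\Omega'},\xi'\rangle.$$
As $m$ commutes with $\mu$, this forces $\chi=\chi'$. The claim follows, and $\chi$ depends only on the $M(\mathcal O_v)$-orbit of $\Omega'$.

Finally, write $\Omega'$ as the $J$-orbit of $\mathrm{Ad}(g)Y$ with $g\in K_v$. Modulo $\mathfrak p$, the conjugate $g^{-1}\mu g$ is a cocharacter of the torus centralising $Y$. There are at most $|W|$ possibilities for it, and each determines the coset $M(\mathcal O_v)Jg$. So there are at most $|W|$ characters $\chi$. This completes the proof of (19). ∎

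For an irreducible representation $\rho=\bigotimes\rho_v$ of $K_0/K(\mathfrak n)$, put $\Xi(\rho)=\prod_v\Xi(\rho_v)$. This is a set of characters of $\widehat{\mathcal O}^\times$. At good places not dividing $\mathfrak n$, the factor is $\{1\}$. By Proposition 6, the divisor bound and Markov's inequality,
$$\mathrm{Prob}\big(|\Xi(\rho)|>s\big)\ll_\varepsilon N^\varepsilon s^{-\kappa}.\tag{20}$$

## 6. The truncated non-cuspidal mass

**Proposition 7.** For all $T\ge0$,
$$\|1_{h\le T}P_{nc}\Pi_R\|^2_{HS}\ll DZ^{-c}(1+T)^r.$$

*Proof.* Let $\eta>0$ be a small constant. Put $\Theta=Z^\eta$ and $\mathcal E=\{h\le\log\Theta\}$. By Lemma 1, it suffices to prove $\|1_{\mathcal E}P_{nc}\Pi_R\|_{HS}^2\ll DZ^{-c}$ for large $Z$.

**Step 1: exceptional types.** Call $\rho$ *ordinary* if $|\Xi(\rho)|\le\Theta^{1/2}$, and *exceptional* otherwise. Let $e_{\rm ord}$ and $e_{\rm exc}$ be the corresponding central idempotents of $K_0/K(\mathfrak n)$. By (20),
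$$\|(k_R*k_R)\otimes e_{\rm exc}\|_*\ll D^{1/2}\Theta^{-\kappa/5}.$$
Apply Lemma 2 to this function, using the first claim of that lemma for central $\gamma$. For small $\eta$ we get
$$\|1_{\mathcal E}\,e_{\rm exc}\Pi_R\|_{HS}^2\ll D\Theta^{-\kappa/5}.\tag{21}$$

**Step 2: a relation between local parameters.** By the spectral theorem ([MW], [D2]), $P_{nc}L^2(X)$ is a direct integral of residual representations and of representations induced from discrete representations of proper Levi subgroups.

Each such $\pi$ embeds, for some $\alpha$, in a space of functions on $U_\alpha(\mathbb A)\backslash G(\mathbb A)$ that transform on the left under $\mu_\alpha(\mathbb A_F^\times)$ by $\delta_{P_\alpha}^{1/2}\omega$. Here $\omega$ is a quasi-character of $F^\times\backslash\mathbb A_F^\times$. For induced representations this holds by definition. For a residual representation, take a non-zero constant term along a maximal parabolic, and then an eigenvector in the finite-dimensional space of maps spanned by its $\mu_\alpha(\mathbb A_F^\times)$-translates.

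Suppose $\pi$ contains the representation $\rho$ of $K_0/K(\mathfrak n)$. Then $\chi=\omega|_{\widehat{\mathcal O}^\times}$ lies in $\Xi(\rho)$. Choose representatives $\Lambda$ and $t_q$ of the infinitesimal character and of the Satake parameters at admissible primes.

The Harish-Chandra and Satake homomorphisms are compatible with passage to $M_\alpha$. Hence $\omega_\infty(s)=s^{\langle\Lambda,\nu\rangle}$ for $s>0$, and $\omega_q(q)=t_q(\nu_q)$, for some $\nu,\nu_q\in\mathcal W$. Write $\chi(q)=\prod_{v\nmid q\infty}\chi_v(q)$. Since $\omega(q)=1$, for every admissible $q$ we have
$$t_q(\nu_q)=\chi(q)^{-1}q^{-\langle\Lambda,\nu\rangle}.\tag{22}$$

**Step 3: local amplifiers.** This step follows [FL2]. In the compact dual torus, let $t^{(1)}=1$, and choose $t^{(2)}$ with $t^{(2)}(\nu)\ne1$ for all $\nu\in\mathcal W$. Put
$$\Psi_i=\sum_p\big(p-p(t^{(i)})\big)\big(p-p(t^{(i)})\big)^*,$$
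where $p$ runs over a finite set of generators of the algebra $\mathbb C[L]^W$. On parameters of unitary representations, $\Psi_i$ is non-negative, and it is small only near $Wt^{(i)}$.

Hence there is $\varepsilon>0$ with the following property. To each $\zeta$ on the unit circle we can assign $i(\zeta)\in\{1,2\}$ such that $\Psi_{i(\zeta)}(t)\ge\varepsilon$ whenever $t$ is such a parameter and $t(\nu)/|t(\nu)|$ lies within $\varepsilon$ of $\zeta$ for some $\nu\in\mathcal W$.

Let $C_2$ exceed the maximum of both $\Psi_i$ on the compact torus, and put $b_i=(\varepsilon-\Psi_i)(C_2-\Psi_i)^{2k}$. For a fixed large $k$, we have $\mathrm{Pl}_q(b_i)\gg1$ for all large $q$, because the limiting measure has full support. Define the self-adjoint Hecke operator
$$a_q^i=1-b_i/\mathrm{Pl}_q(b_i).$$
As a function on $G(\mathbb Q_q)$, it vanishes on $K_q$ and is supported in $\|g\|\le q^C$. Its eigenvalues are bounded on the tempered spectrum, and are at least $1$ wherever $\Psi_i\ge\varepsilon$.

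**Step 4: localising $\Lambda$ and $\chi$.** Let $\Lambda_0$ run over the points of size $O(R)$ in a lattice of mesh $(\log\Theta)^{-2}$ in $\mathrm{Hom}(L,i\mathbb R)$. Fix the Fourier–Laplace transform $g$ of a bump function on $L_{\mathbb R}$. Choose it so that $|g(\Lambda)|\ge\frac12$ when $|\mathrm{Im}\,\Lambda|\le1$ and $\mathrm{Re}\,\Lambda$ is in the bounded range of §2.3.

For $1\le k\le|W|$, let $e_{k,\Lambda_0}(\Lambda)$ be the $k$-th elementary symmetric function of the numbers $g(\sigma\Lambda-\Lambda_0)$, $\sigma\in W$. These are multipliers whose distributions have uniformly bounded support. For $\mathrm{Re}\,\Lambda$ in the range above,
$$\sum_{k,\Lambda_0}|e_{k,\Lambda_0}(\Lambda)|^2\ll(\log\Theta)^C,\qquad\sum_k|e_{k,\Lambda_0}(\Lambda)|^2\gg1\ \text{ if }|\mathrm{Im}(\Lambda-\Lambda_0)|\le1.\tag{23}$$
The first bound follows from the rapid decay of $g$. The second holds because a monic polynomial with a root of modulus at least $\frac12$ cannot have all its lower coefficients small.

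Let $z_\chi$ be the sum of the central idempotents of the ordinary $\rho$ with $\chi\in\Xi(\rho)$. Then $\sum_\chi z_\chi\le\Theta^{1/2}$.

**Step 5: amplification.** Let $\mathcal Q$ be the set of admissible primes in $[\Theta/2,\Theta]$. Then $|\mathcal Q|\gg\Theta/\log\Theta$. For each index $\iota=(k,\Lambda_0,\nu,\chi)$ with $\nu\in\mathcal W$, put
$$f_\iota=\big(k_R^{\,e_{k,\Lambda_0}}\otimes z_\chi\big)*\sum_{q\in\mathcal Q}a_q^{\,i(\zeta_q)},\qquad\zeta_q=\chi(q)^{-1}q^{-\langle\Lambda_0,\nu\rangle}.$$
Each $f_\iota$ acts by a scalar on the $(\tau,\rho)$-isotypic part of each $\pi$.

Suppose $\pi$ is non-cuspidal, $\rho$ is ordinary, and $\Delta\le R^2$ on this part. Take $\chi$ and $\nu$ from (22), and take $\Lambda_0$ nearest to $i\,\mathrm{Im}\,\Lambda$. Then $t_q(\nu_q)/|t_q(\nu_q)|=\zeta_q+O(1/\log\Theta)$, so every term in the sum over $q$ has eigenvalue at least $1$. With (23), this gives the operator inequality
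$$|\mathcal Q|^2\,e_{\rm ord}P_{nc}\Pi_R\ll\sum_\iota\mathbf R(f_\iota*f_\iota^*).\tag{24}$$

Now expand:
$$\sum_\iota f_\iota*f_\iota^*=\sum_{q,q'\in\mathcal Q}\ \sum_{i,i'\in\{1,2\}}F_{q,q'}^{i,i'},\qquad F_{q,q'}^{i,i'}=b_{q,q'}^{i,i'}*a_q^i*a_{q'}^{i'}.$$
Here $b_{q,q'}^{i,i'}$ is the sum, over a subset of the indices $\iota$, of the functions $\big(k_R^e*(k_R^e)^*\big)\otimes z_\chi$ with $e=e_{k,\Lambda_0}$. It is supported in a fixed compact subset of $G(\mathbb R)\times K_0$.

In each irreducible unitary representation of $G(\mathbb R)\times K_0$, it acts as $f_R*f_R$ times a scalar of size $O(\Theta^{1/2}\log^C\Theta)$. The Plancherel theorem and (6) give
$$\|F_{q,q'}^{i,i'}\|_*\ll\Theta^{1/2}(\log\Theta)^CD^{1/2}.$$
If $q\ne q'$, then $F_{q,q'}^{i,i'}$ vanishes on $Z_G(\mathbb Q)$, because $a_q^i$ vanishes on $K_q$.

Compress (24) to $\mathcal E$, take traces, and apply Lemma 2 with $\Theta^C$ in place of $\Theta$. The result is
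$$|\mathcal Q|^2\,\|1_{\mathcal E}\,e_{\rm ord}P_{nc}\Pi_R\|_{HS}^2\ll D\,\Theta^{1/2}(\log\Theta)^C\big(|\mathcal Q|+\Theta^CZ^{-c}\big).$$
For small $\eta$ this gives $\|1_{\mathcal E}\,e_{\rm ord}P_{nc}\Pi_R\|_{HS}^2\ll D\Theta^{-1/3}$. Together with (21), it proves the proposition. ∎

## 7. Proofs of the theorems

**Proof of Theorem A.** Insert Proposition 7, with $bR\log Z$ in place of $R$, into Proposition 5. This gives $\dim\Pi_RL^2_{\rm res}\ll DZ^{-c}(\log Z)^C$. ∎

For the other two theorems we compare traces. Put $\mathcal E=\{h\le\eta\log Z\}$ with $\eta$ small. Its complement $\mathcal E'$ has volume $O(Z^{-c})$. Let $\mathbf B$ be a convolution operator on $\mathcal H$ with $\|(1+\Delta/R^2)^d\,\mathbf B\|\ll1$. It commutes with $\Delta$ and with the cuspidal and residual projections. We have
$$\mathrm{tr}(\mathbf B|L^2_{\rm cusp})-\mathrm{tr}(1_{\mathcal E}\mathbf B1_{\mathcal E})=\mathrm{tr}(1_{\mathcal E'}P_c\mathbf B1_{\mathcal E'})-\mathrm{tr}(1_{\mathcal E}P_{nc}\mathbf B1_{\mathcal E}).$$
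Decompose the spectrum of $\Delta$ dyadically. The two operators on the right then have trace norm
$$\ll\sum_{i\ge0}2^{-2di}\Big(\|1_{\mathcal E'}P_c\Pi_{2^iR}\|_{HS}^2+\|1_{\mathcal E}P_{nc}\Pi_{2^iR}\|_{HS}^2\Big)\ll DZ^{-c},$$
by (9) and Proposition 7. In the same way, Theorem A bounds the trace of $\mathbf B$ on $L^2_{\rm res}$. Therefore
$$\mathrm{tr}(\mathbf B|L^2_*)=\mathrm{tr}(1_{\mathcal E}\mathbf B1_{\mathcal E})+O(DZ^{-c}),\qquad *\in\{\mathrm{cusp},\mathrm{disc}\}.\tag{25}$$
The trace on the right is the integral over $\mathcal E$ of the kernel of $\mathbf B$ on the diagonal.

**Proof of Theorem C.** Only the components $e_\tau*f_S*e_\tau$ contribute to either side, so we may assume that $f_S$ is one of them. It is bi-invariant under a principal congruence subgroup of some fixed level $\mathfrak n_S$ supported in $S$.

Take the level $\mathfrak n\mathfrak n_S$, $R=1$, and $f=f_S\otimes e_{K^S(\mathfrak n)}$. Then $\|f\|_*\ll D^{1/2}$, and (25) applies to $\mathbf B=\mathbf R(f)$. For large $N$, the only element of $Z_G(\mathbb Q)$ in $K^S(\mathfrak n)$ is $1$. By Lemma 2,
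$$\mathrm{tr}(\mathbf R(f)|L^2_*)=\frac{\mathrm{vol}\,X}{\mathrm{vol}\,K^S(\mathfrak n)}\big(f_S(1)+O(N^{-c})\big).$$
This is the first assertion.

Sauvageot's density principle states that, for positive measures, convergence on all the functions $\pi\mapsto\mathrm{tr}\,\pi(f_S)$ implies the limit multiplicity property. See [Sau], with the proof completed in [T], and [FLM, §2]. ∎

**Proof of Theorem B.** Fix $\mathfrak n$ such that $\Gamma$ contains $\Gamma(\mathfrak n)=G(\mathbb Q)\cap K(\mathfrak n)$. Pull-back to $\Gamma(\mathfrak n)\backslash G(\mathbb R)$, followed by extension by zero, embeds $L^2(\Gamma\backslash G(\mathbb R))$ in $L^2(X)^{K(\mathfrak n)}$. This embedding is $G(\mathbb R)$-equivariant, is a multiple of an isometry, and respects the cuspidal, residual and continuous parts.

Since $\Gamma$ is bounded in $G(\mathbb A_f)$, the restriction of $h$ to $G(\mathbb R)$ is $\Gamma$-invariant up to $O(1)$. So (9), Proposition 7 and Theorem A pass to this subspace. Hence so does (25), with $\mathcal E$ now the image of $\{g\in G(\mathbb R):h(g)\le\eta\log Z\}$. In particular, $N_{\rm res}(R)\ll R^{d-c}$.

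Let $\theta_1\ge0$ be even, of integral $1$, with smooth compactly supported Fourier transform. Put $\theta^R=1_{[-R,R]}*\theta_1$, and apply (25) to $\mathbf B=\theta^R(\sqrt\Delta)$. Its kernel is $\sum_{\gamma\in\Gamma}k_{\theta^R}(x^{-1}\gamma y)$.

The function $k_{\theta^R}$ has bounded support, and $\|k_{\theta^R}\|_*\ll R^{d/2}$ by (5). Tensor it with the characteristic function of a compact bi-$K(\mathfrak n)$-invariant subset of $G(\mathbb A_f)$ containing $\Gamma$. Lemma 2, with $S$ containing the divisors of $\mathfrak n$, shows that the non-central $\gamma$ contribute $O(R^{d-c})$. By (5), the central ones contribute
$$|\Gamma\cap Z_G|\;\mathrm{vol}(\Gamma\backslash G(\mathbb R))\;c_d(\dim\tau)^2R^d+O(R^{d-c}).$$
The product of the first two factors is the Riemannian volume of $\Gamma\backslash G(\mathbb R)/K_\infty$.

Finally, for $\lambda\ge0$ and every $k$,
$$\theta^{R-\sqrt R}(\lambda)-O_k\big((R+\lambda)^{-k}\big)\le1_{[0,R]}(\lambda)\le\theta^{R+\sqrt R}(\lambda)+O_k\big((R+\lambda)^{-k}\big).$$
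Sum over the cuspidal or the discrete eigenvalues of $\sqrt\Delta$, whose number grows polynomially. Dividing by $\dim\tau$ gives the theorem. ∎
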